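\documentclass[11pt]{article}
\usepackage{amssymb, amsfonts, amsmath}
\usepackage{latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\demo}{\noindent {\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\clip}{clip}

\title{The conjugacy problem \\ for piecewise linear homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the conjugacy problem for rational piecewise linear homeomorphisms is unsolvable in every dimension
$d\geqslant 2$, whether the conjugator is required to be piecewise linear or only continuous. For $d\geqslant 4$,
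topological conjugacy of these maps is as hard as its definition allows: it is $\Sigma^1_1$-complete, even when one of
the two maps is fixed. For $d\geqslant 5$, we construct a piecewise linear family with a single real parameter on which
topological conjugacy is complete analytic, and hence not Borel.
\end{abstract}

\section{Introduction}\label{intro}

Let $M$ be a compact triangulated manifold of dimension $d$, and let $f,f'$ be homeomorphisms of $M$. We write $f\sim
f'$, and call $f$ and $f'$ \emph{topologically conjugate}, if $f'=hfh^{-1}$ for some homeomorphism $h$ of $M$. The
classification of dynamical systems up to this relation was proposed as a general programme by Smale~\cite{Sm}. Here we
consider maps which are piecewise linear (PL) with rational data. Such a map is a finite list of rational numbers, so
one can ask for an algorithm which decides conjugacy, either in the topological sense or inside the PL group.

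On the interval, both relations are well understood. The topological class of an increasing PL map is read off from the
finite pattern of signs of $f(x)-x$. The PL conjugacy classes were described by Brin and Squier~\cite{BS}, and
algorithms for Thompson's group and its relatives can be found in~\cite{KM}. Much less is known about the PL groups in
higher dimensions (see~\cite{CR}). Piecewise affine maps of the plane can simulate Turing machines~\cite{Mo,KCG}, which
makes questions about individual orbits undecidable. On the Cantor set, conjugacy is undecidable for cellular
automata~\cite{JK,Sa} and in the Brin--Thompson group $2V$~\cite{Sa}. To our knowledge, the problem for PL
homeomorphisms of manifolds was open. Theorem~\ref{two} settles it in the negative for every $d\geqslant 2$, and for
both kinds of conjugator at once.

Unsolvability alone does not exclude a classification by invariants, and there is a second line of work which does.
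Hjorth~\cite{Hj} showed that conjugacy of homeomorphisms of the interval is as complicated as isomorphism of countable
structures. Foreman and Gorodetski~\cite{FG} proved that topological conjugacy of smooth diffeomorphisms is not a Borel
relation in dimension at least five, and Foreman and Weiss~\cite{FW} proved the same for measure isomorphism of
diffeomorphisms of the torus. These constructions store an infinite object in a map by means of infinitely many
independent perturbations. They therefore say nothing about maps given by finitely many linear pieces, or about families
with finitely many parameters.

Our main results show that the same complexity is present there. For $d\geqslant 4$, Theorem~\ref{four} reduces
isomorphism of computable linear orders to topological conjugacy of rational PL homeomorphisms, which is consequently
$\Sigma^1_1$-complete. In particular, it lies outside the arithmetical and hyperarithmetical hierarchies. For
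$d\geqslant 5$, Theorem~\ref{five} gives one rational PL isotopy $(f_t)_{t\in[-1,1]}$ such that $\{(t,t')\mid f_t\sim
f_{t'}\}$ is not a Borel subset of the square.

The difficulty is that a conjugacy has to preserve all of the dynamics. If a map simulates a machine, then it usually
remembers the computation, whereas we want it to remember only the isomorphism type of the output. We avoid this by
running the machine on the directions normal to an attracting arc of fixed points, where it is topologically invisible.
Its only effect is to displace slightly the limits of certain orbits. A second arc of fixed points, of saddle type,
detects these displacements along an open subset of the arc, and the order type of the components of this subset
determines the conjugacy class. The use of heteroclinic orbits to produce conjugacy invariants goes back to
Palis~\cite{Pa}, and the coding of a linear order by a family of intervals is the one used in~\cite{Hj}.

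Throughout, maps are composed from right to left, $|\cdot|$ is the maximum norm, $r^+=\max(r,0)$, and
$\N=\{1,2,\ldots\}$. A \emph{box} is a product of compact intervals with non-empty interior and rational endpoints.

Section~\ref{prelim} fixes the algorithmic setting and lists the results that we quote. In Section~\ref{machines},
machines are turned into PL homeomorphisms which permute boxes. Section~\ref{criterion} contains the conjugacy
criterion for maps with two connected arcs of fixed points, and Section~\ref{realize} constructs PL maps to which it
applies. The three theorems are deduced in Section~\ref{negative}. We end with some questions in Section~\ref{open}.

\section{Algorithmic and topological preliminaries}\label{prelim}

A map on a compact polyhedron is \emph{rational PL} if it is affine, with rational coefficients, on each simplex of a
finite triangulation with rational vertices. Fix a box $C\subset\R^d$ and a rational PL embedding of $C$ in $M$ (the
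case $M=C$ is allowed). Let $G_d$ be the group of rational PL homeomorphisms of $C$ which are the identity on $\partial
C$. Extending by the identity, we regard $G_d$ as a subgroup of $\Homeo(M)$. Any two boxes are affinely equivalent, so
we choose coordinates on $C$ as convenient. We study two problems.

\begin{itemize}
\item The \textbf{conjugacy problem} for $G_d$: given $f,f'\in G_d$, decide whether they are conjugate in $G_d$.
Products and equality in $G_d$ are computable, so the set of positive instances is recursively enumerable.
\item The \textbf{topological conjugacy problem} for $G_d$: given $f,f'\in G_d$, decide whether $f\sim f'$. This asks
for the existence of a real number (coding $h$ and $h^{-1}$) which satisfies an arithmetical condition. So the set of
positive instances is $\Sigma^1_1$.
\end{itemize}

We use the following three facts from logic. A sequence $(L_e)_{e\geqslant 0}$ of linear orders on $\N$ is
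\emph{uniformly computable} if the relation $i<_{L_e}j$ is decidable from $(e,i,j)$.

\begin{itemize}
\item[(F1)] There are disjoint recursively enumerable sets $A_0,A_1\subset\N$ such that no recursive set contains $A_0$
and is disjoint from $A_1$ (see~\cite{Ro}).
\item[(F2)] There is a uniformly computable sequence $(L_e)$ such that $\{e\mid L_e\cong L_0\}$ is
$\Sigma^1_1$-complete. One takes for $L_0$ the order of Harrison~\cite{Ha}; see~\cite{GK}.
\item[(F3)] Isomorphism of linear orders on $\N$ is a complete analytic set of pairs, and isomorphism on any Borel class
of countable structures is Borel reducible to it~\cite{FS}.
\end{itemize}

Our invariant will be a linear order up to reversal. To remove this ambiguity, put $L^\sharp=\mathbb{Q}+2+L+1$,
transported to $\N$ in a fixed computable way.

\begin{lem}\label{sharp}
The orders $L^\sharp$ and $L'^\sharp$ are never anti-isomorphic, and they are isomorphic if and only if $L\cong L'$.
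\end{lem}

\demo Each has a greatest element and no least one. The summand $2$ is the first pair of consecutive elements, and $L$
is what lies between this pair and the greatest element. \qed

We also need two extension lemmas.

\begin{lem}\label{extend}
Let $B_1,\ldots,B_r$ be disjoint boxes in the interior of a box $C\subset\R^m$, where $m\geqslant 2$. Let $g_i\colon
B_i\to\Int C$ be orientation preserving rational PL embeddings with disjoint images. Then some rational PL
homeomorphism of $C$ is the identity on $\partial C$ and extends all the $g_i$.
\end{lem}

\demo By the disc theorem \cite[Theorem 3.34]{RS}, two orientation preserving PL embeddings of a ball in the interior of
a connected oriented PL manifold of the same dimension are ambient isotopic relative to the boundary. Apply it $r$ times,
each time in the complement of the balls already in place, which is connected because $m\geqslant 2$. This gives a PL
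extension $g$.

To make it rational, choose a rational triangulation $\mathcal T$ of $C$ in which the $B_i$ are subcomplexes and the
$g_i$ are affine on simplices, and a subdivision on whose simplices $g$ is affine. Move each vertex of the subdivision
to a nearby rational point of the same open simplex of $\mathcal T$. Send it to its prescribed image if it lies in
$\partial C$ or in some $B_i$, and to a rational point near its old image otherwise. A sufficiently small perturbation
of this kind is still a homeomorphism. \qed

\begin{lem}\label{collar}
Let $X\subset\Int C$ be a box and $f$ an orientation preserving rational PL homeomorphism of $X$. Then $f$ extends to an
element of $G_d$ under which the backward orbit of every point of $\Int C\setminus X$ tends to $\partial C$.
\end{lem}

\demo Take any extension $g$ given by Lemma~\ref{extend}. Identify $C\setminus\Int X$ with $\partial X\times[0,1]$ by a
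rational PL map, and let $\nu$ be the second coordinate, with $\nu=0$ on $\partial X$. Since $g$ is bi-Lipschitz, there
is an integer $k>1$ such that $\nu\circ g\leqslant\beta\circ\nu$, where $\beta(r)=\min(kr,\,1-(1-r)/k)$. On the collar,
replace $g$ by $g'=(\id\times\beta^{-2})\circ g$. Then $\nu\circ g'^{-1}\geqslant\beta\circ\nu$, and $\beta^n(r)\to 1$
for every $r>0$. \qed

\section{Machines and orbits of boxes}\label{machines}

We code words by intervals, as in~\cite{Mo}. To obtain a bijection from an irreversible machine we walk around its
graph of configurations, following Lange, McKenzie and Tapp~\cite{LMT}.

A \emph{machine} has a finite set of states, a finite alphabet containing $0$, $1$ and a bottom symbol $\$$, and a finite
set of rules. A \emph{configuration} is a triple $(\sigma,u,v)$, where $\sigma$ is a state and $u,v$ are words in which
$\$$ occurs exactly once, at the end. A \emph{rule} has the form $(\sigma,u,v)\to(\sigma',u',v')$, where $\$$ can occur
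only as a last letter, $u$ ends in $\$$ if and only if $u'$ does, and likewise for $v$ and $v'$. Each rule has a left and
a right \emph{side}, and sides of different rules are regarded as different. A side $(\sigma,u,v)$ \emph{matches} the
configurations with state $\sigma$ whose two words begin with $u$ and $v$. The rule is applied by changing the state and
replacing these prefixes.

We always require that a configuration be matched by at most one left side, and that no rule decrease the total length
of the two words. Thus a machine is a deterministic Turing machine which can insert cells but cannot delete them. It can
carry out any algorithm, overwriting with blanks the cells that it no longer needs. In addition, each rule carries a
\emph{label}, which is an increasing rational PL homeomorphism of $[-2,2]$. Labels have no influence on the computation,
and are the identity unless otherwise stated.

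Form the graph whose vertices are the configurations, with an edge for each application of a rule. Any two runs in one
component eventually merge. So, if the run from $c$ never repeats a configuration, then the component of $c$ is a tree.
Each vertex has finitely many ancestors, because their lengths are bounded.

A \emph{dart} is a pair $\delta=(c,\rho)$, where $\rho$ is a side matching $c$; in other words, it is an end of an edge.
Its label $\ell_\delta$ is the label of the rule if $\rho$ is a left side, and the inverse of that label otherwise. Let
$\iota$ exchange the two darts of each edge. Fix a cyclic order on the set of all sides, and put
$\pi(c,\rho)=(c,\rho')$, where $\rho'$ is the next side after $\rho$ that matches $c$. Then $\tau=\pi\iota$ is a
permutation of the darts.

\begin{lem}\label{walk}
\begin{itemize}
\item[(i)] If the run from $c$ halts after at least one step, then the darts in the component of $c$ form a single
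finite cycle of $\tau$.
\item[(ii)] Let $c_0\to c_1\to\cdots$ be an infinite run without repetitions, and let $\delta_i$ be the outgoing dart
at $c_i$. Then the forward $\tau$-orbit of $\delta_0$ passes through $\delta_1,\delta_2,\ldots$ in this order. The
labels met from $\delta_0$ up to, but excluding, $\delta_i$ have composite $\ell_{\delta_{i-1}}\cdots\ell_{\delta_0}$.
\end{itemize}
\end{lem}

\demo Suppose that $\tau$ crosses an edge which leads into a finite subtree. By induction on the size of the subtree, it
then crosses every edge of the subtree once in each direction and comes back along the first edge, and the labels met on
the way cancel. In~(i), the component is the finite tree of ancestors of the halting configuration. In~(ii), each edge
at $c_{i+1}$ which is not on the run leads into a finite tree of ancestors. \qed

For each letter $a$, choose an increasing rational affine map $\theta_a$ of $\R$ so that the intervals
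$I_a=\theta_a[-1,1]$ are disjoint, lie in $(-1,1)$, and satisfy $I_0<I_{\$}<I_1$. For a word $u=a_1\cdots a_k$ put
$\theta_u=\theta_{a_1}\cdots\theta_{a_k}$ and $I_u=\theta_u[-1,1]$. If neither of two words is a prefix of the other,
then their intervals are disjoint.

Let $m\geqslant 2$ and $K=[-1,1]^2\times[-2,2]^{m-2}$. Labels act on the third coordinate of $K$; if $m=2$ we assume
that all of them are trivial. Choose disjoint boxes $K_\rho\subset(-9,9)^m$, one for each side $\rho$, and let
$\chi_\rho\colon K\to K_\rho$ be the affine bijection which is increasing in each coordinate separately. For a dart
$\delta=((\sigma,u,v),\rho)$, put
 $$
\chi_\delta=\chi_\rho\circ(\theta_u\times\theta_v\times\id), \qquad [\delta]=\chi_\delta(K).
 $$
Distinct darts have disjoint boxes $[\delta]$.

\begin{prop}\label{sim}
There is a rational PL homeomorphism $g$ of $[-9,9]^m$, equal to the identity on the boundary, such that
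$g\chi_\delta=\chi_{\tau\delta}\,\ell_\delta$ for every dart $\delta$.
\end{prop}

\demo Let $\rho=(\sigma,u,v)$ and $\rho'=(\sigma',u',v')$ be the left and right sides of a rule with label $\ell$. The
map
 $$
\chi_{\rho'}\circ(\theta_{u'}\theta_u^{-1}\times\theta_{v'}\theta_v^{-1}\times\id)\circ\ell\circ\chi_\rho^{-1}
 $$
takes the box $\chi_\rho(I_u\times I_v\times[-2,2]^{m-2})$ onto the corresponding box in $K_{\rho'}$. These maps and
their inverses have disjoint domains and disjoint images. By Lemma~\ref{extend} they extend to a homeomorphism $g_1$,
and $g_1\chi_\delta=\chi_{\iota\delta}\,\ell_\delta$.

Let $N$ bound the lengths of the words in the rules. The \emph{type} of a configuration is obtained by truncating each
of its two words to length at most $N$. There are finitely many types, and the type determines which sides match. For
each type $(\sigma,u,v)$ and each side $\rho$ matching it, consider the box $\chi_\rho(I_u\times
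I_v\times[-2,2]^{m-2})$, and map it by $\chi_{\rho'}\chi_\rho^{-1}$, where $\rho'$ is the next matching side. This
permutes finitely many disjoint boxes, so it extends to a homeomorphism $g_2$ with $g_2\chi_\delta=\chi_{\pi\delta}$.
Take $g=g_2g_1$. \qed

\section{Arcs of fixed points and topological conjugacy}\label{criterion}

Let $d\geqslant 4$. We write the points of $\R^d$ as $(p,\alpha)$, with $p=(y,q)\in\R\times\R^{d-2}$ and $\alpha\in\R$.
Put
 $$
P=[-1000,1000]^{d-1},\qquad J=[-3,3],\qquad X=P\times J.
 $$
Fix a rational number $0<\mu\leqslant 1/100$. Choose increasing rational PL homeomorphisms $\kappa$ and $\kappa_1$ of
$[-1000,1000]$, both equal to $r\mapsto\mu r$ on $[-100,100]$. The only interior fixed point of $\kappa$ is to be $0$.
Those of $\kappa_1$ are to be $0$, a repelling point $200$, and an attracting point $300$. Define
 $$
\varphi(y,q)=(\kappa_1(y),\kappa(q)),\qquad \eta_p(\alpha)=\alpha+\tfrac12\,\mathrm{sign}(\alpha)\,
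\min\big(|\alpha|,\ 3-|\alpha|,\ (|p|-500)^+\big),
 $$
where $\kappa$ acts on each coordinate of $q$. Each $\eta_p$ is an increasing homeomorphism of $J$, and it is the
identity when $|p|\leqslant 500$. Put $a=100\mu$, and
 $$
B=\{|p|\leqslant 100\},\qquad D=\{a\leqslant|p|\leqslant 100\},\qquad S=\{(y,0)\mid a\leqslant y\leqslant 100\}.
 $$
Then $D$ is a fundamental domain for $\varphi$ on the punctured basin of the sink $0$. The segment $S$ is the part of
$D$ lying on the unstable manifold of the saddle $(200,0)$.

A homeomorphism $f$ of $X$ is \emph{admissible} if it has the following four properties.
\begin{itemize}
\item[(A1)] $f(p,\alpha)=(\varphi(p),\eta_p(\alpha))$ when $p\notin\Int B$. On $B\times\{|\alpha|\geqslant 2\}$, the map
$f$ does not change $\alpha$.
\item[(A2)] On $B\times J$, the iterates $f^k$ converge uniformly to a map $(p,\alpha)\mapsto(0,\Omega_p(\alpha))$.
\item[(A3)] For each $p\in D$, the map $\Omega_p$ is an increasing homeomorphism of $J$.
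\item[(A4)] There are continuous functions $y_-,y_0,y_+\colon J\to(a,100)$, equal to $6$ for $|\alpha|\geqslant 2$, such
that at each $\alpha$ either $y_-=y_0=y_+$ or $y_-<y_0<y_+$. The function $y\mapsto\Omega_{(y,0)}(\alpha)$ on $[a,100]$
equals $\alpha$ outside $(y_-,y_+)$, is strictly increasing on $[y_-,y_0]$, and is strictly decreasing on $[y_0,y_+]$.
\end{itemize}
For such an $f$, define the open set
 $$
O(f)=\{\alpha\mid y_-(\alpha)<y_+(\alpha)\}\subset(-2,2).
 $$
Two admissible maps are \emph{compatible} if they agree on $B\times\{|\alpha|\geqslant 2\}$. They then agree on
$\partial X$. If they are rational PL, we extend both to elements of $G_d$ by the same map on $C\setminus\Int X$, chosen
as in Lemma~\ref{collar}.

\begin{thm}\label{main}
Let $f$ and $f'$ be compatible admissible rational PL maps, with $O(f)\neq\emptyset$.
\begin{itemize}
\item[(i)] If an increasing homeomorphism of $[-2,2]$ takes $O(f)$ onto $O(f')$, then $f\sim f'$.
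\item[(ii)] If $f\sim f'$, then a homeomorphism of $J$ takes $O(f)$ onto $O(f')$.
\end{itemize}
\end{thm}

\demo We mark the data of $f'$ with primes. By (A1), $f(B\times J)=\mu B\times J$. By (A2) and (A3), $f$ fixes the arc
$\{0\}\times J$ pointwise, and this arc equals $\bigcap_{k\geqslant 0}f^k(B\times J)$.

We start with (ii). The fixed set of $f$ in $M$ consists of $M\setminus\Int C$, finitely many points of $\partial
P\times J$, and the three arcs $A_y=\{(y,0)\}\times J$ with $y=0,200,300$. These three are its only components which are
arcs. Call a point $b$ on one of them \emph{branching} if the orbits which converge to $b$ in backward time have
infinitely many different limits in forward time. A conjugacy preserves this property.

By Lemma~\ref{collar}, every orbit converging to $b$ in backward time lies in $X$. If $b\in A_0\cup A_{300}$, then the
only such orbit is $\{b\}$. If $b=((200,0),\alpha)$, then these orbits are those of the points $((y,0),\alpha)$ with $y$
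near $200$. Their forward limits are $b$, the point $((300,0),\alpha)$, and the points $(0,\Omega_p(\alpha))$ with $p\in
S$. By (A4), the set of branching points is therefore $\{(200,0)\}\times O(f)$. So a conjugacy preserves $A_{200}$ and
takes $O(f)$ onto $O(f')$.

For (i), we construct a homeomorphism $H$ of $X$, equal to the identity on $\partial X$, with $Hf=f'H$.

\medskip\noindent
\textbf{Step 1: the rectangle $S\times J$.} Put $F(\alpha)=\max_{p\in S}\Omega_p(\alpha)$. By (A3) and (A4), this is an
increasing homeomorphism of $J$ which moves each point of $O(f)$ to the right and fixes all other points. On each
component of $O(f)$ it is therefore conjugate, by an increasing map, to the translation $r\mapsto r+1$ of $\R$. The same
holds for $F'$. Alter the given homeomorphism of $[-2,2]$ inside each component, and extend it by the identity. We
obtain an increasing bijection $h$ of $J$, hence a homeomorphism, with $h(O(f))=O(f')$ and $hF=F'h$.

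We now define $Y(y,\alpha)\in[a,100]$ so that
\begin{equation}\label{match}
\Omega'_{(Y(y,\alpha),0)}(h(\alpha))=h\big(\Omega_{(y,0)}(\alpha)\big).
\end{equation}
In what follows, $y_-,y_0,y_+$ are evaluated at $\alpha$, and $y'_-,y'_0,y'_+$ at $h(\alpha)$. Let $Y(\cdot,\alpha)$ map
$[a,y_-]$ and $[y_+,100]$ affinely and increasingly onto $[a,y'_-]$ and $[y'_+,100]$. There, both sides
of~(\ref{match}) equal $h(\alpha)$. For $y\in[y_-,y_0]$, let $Y(y,\alpha)$ be the solution of~(\ref{match}) in
$[y'_-,y'_0]$, and similarly on $[y_0,y_+]$. The solution exists and is unique, since both sides run strictly
monotonically through $[h(\alpha),hF(\alpha)]$.

The graph of $Y$ is a union of four closed sets, so $Y$ is continuous. Thus $(y,\alpha)\mapsto(Y(y,\alpha),h(\alpha))$
is a homeomorphism $H_0$ of $S\times J$, and it is the identity where $|\alpha|\geqslant 2$.

\medskip\noindent
\textbf{Step 2: the fundamental domain $D\times J$.} By (A3), the map $W(p,\alpha)=(p,\Omega_p(\alpha))$ is a
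homeomorphism of $D\times J$, and so is $W'$. By~(\ref{match}),
 $$
W'H_0W^{-1}(y,\beta)=(\widetilde Y(y,\beta),h(\beta)),
 $$
where each $\widetilde Y(\cdot,\beta)$ is a homeomorphism of $[a,100]$ fixing the endpoints. Let $Z=\{a\leqslant
y\leqslant 100,\ |q|\leqslant a\}\subset D$. Define a homeomorphism $T$ of $D\times J$ by
 $$
T(y,q,\beta)=\Big(\tfrac{|q|}{a}\,y+\big(1-\tfrac{|q|}{a}\big)\widetilde Y(y,\beta),\ q,\ h(\beta)\Big)
\quad\text{on } Z\times J,
 $$
and by $T(p,\beta)=(p,h(\beta))$ elsewhere. Put $H=W'^{-1}TW$. This map extends $H_0$, preserves $q$, and preserves
$Z\times J$. It does not change $p$ outside $Z\times J$, and it is the identity where $|\alpha|\geqslant 2$.

For $p\in\partial D$ we have $H(p,\alpha)=(p,\Omega_p'^{-1}h\,\Omega_p(\alpha))$. For $p\in\partial B$, both $f$ and
$f'$ send $(p,\alpha)$ to $(\mu p,\alpha)$, so $\Omega_{\mu p}=\Omega_p$ and $\Omega'_{\mu p}=\Omega'_p$. Hence $Hf=f'H$
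on $\partial B\times J$.

\medskip\noindent
\textbf{Step 3: the basin of $A_0$.} Let $U=\{p\in\Int P\mid y<200\}$. The sets $f^k(D\times J)$, $k\in\mathbb{Z}$, tile
$(U\setminus\{0\})\times J$, and the same is true for $f'$. By Step~2, the formula $Hf^k=f'^kH$ extends $H$ to a
homeomorphism of this set. Put $H(0,\alpha)=(0,h(\alpha))$.

If the $f$-orbit of a point $b$ tends to $(0,\beta)$, then by construction the $f'$-orbit of $H(b)$ tends to
$(0,h(\beta))$. By (A2), for $b\in f^k(D\times J)$ with $k$ large, $b$ and $H(b)$ are uniformly close to these limits.
So $H$ is continuous along $A_0$.

\medskip\noindent
\textbf{Step 4: the stable set of $A_{200}$.} For $p\in\Int P$, let
$E_p=\lim_k\eta_{\varphi^k(p)}\cdots\eta_{\varphi(p)}\eta_p$. Locally uniformly in $p$, all but finitely many factors
are trivial. Hence $(p,\widehat\alpha)$, with $\widehat\alpha=E_p(\alpha)$, are coordinates on $\Int P\times J$, and
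$\widehat\alpha=\alpha$ on $B\times J$. In these coordinates both $f$ and $f'$ equal $\varphi\times\id$ outside $\Int
B\times J$. For $y\geqslant 200$ we put $H(p,\widehat\alpha)=(p,h(\widehat\alpha))$, which commutes with
$\varphi\times\id$.

To check continuity, let $b_j\in U\times J$ tend to a point $b=((200,q),\widehat\alpha)$ of $\Int P\times J$. Then
$f^{k_j}(b_j)\in D\times J$ for some $k_j\to\infty$. The $q$-coordinate of $f^{k_j}(b_j)$ tends to $0$ and its
$y$-coordinate is positive. So, for large $j$, this point lies in $Z\times J$, and its distance to $S\times J$ tends to
$0$. Applying $H$ keeps its $q$-coordinate, keeps $y$ in $[a,100]$, and gives a last coordinate tending to
$h(\widehat\alpha)$. Now apply $f'^{-k_j}$. Since $\kappa_1^{-k_j}[a,100]$ shrinks to the point $200$, we get
$H(b_j)\to((200,q),h(\widehat\alpha))=H(b)$.

\medskip\noindent
\textbf{Step 5: the boundary.} By compatibility and (A1), $H$ is the identity where $|\widehat\alpha|\geqslant 2$. As
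$p\to\partial P$, the $\varphi$-orbit of $p$ stays for longer and longer in $\{|p|\geqslant 502\}$. There, $\eta_p$ is
one fixed map which pushes every point of $(-3,3)\setminus\{0\}$ away from $0$. No $\eta_p$ decreases $|\alpha|$. So the
interval $E_p^{-1}[-2,2]$ shrinks to $0$, and the change made by $H$ to $\alpha$ tends to $0$.

Outside $B\times J$, the map $H$ changes $p$ only on the sets $f^{-k}(Z\times J)$, and there by at most
$200-\kappa_1^{-k}(a)$. This also tends to $0$ as $p\to\partial P$, because then $k\to\infty$. Hence $H$ extends
continuously by the identity on $\partial P\times J$. It is a continuous bijection of $X$, so it is a homeomorphism, and
$Hf=f'H$. Finally, extend it by the identity to $M$. \qed

\section{Realizing linear orders}\label{realize}

Order the finite binary words by the rule $w0u<w<w1v$, for all binary words $w,u,v$. This is the order in which the
intervals $I_{w\$}$ lie on the line. These intervals have pairwise disjoint neighbourhoods $\theta_w(V)$, where
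$V\subset(-1,1)$ is a small open interval around $I_{\$}$. A \emph{tree} will now mean an infinite set of binary words
which is closed under taking prefixes. We give it the induced order.

\begin{lem}\label{gaps}
Let $\mathcal T$ be a tree, and let $O=\bigcup_{w\in\mathcal T}O_w$, where $O_w$ is a non-empty open subinterval of
$I_{w\$}$. Let $\mathcal T'$ and $O'$ be another such pair. If $\mathcal T\cong\mathcal T'$ as linear orders, then an
increasing homeomorphism of $[-2,2]$ takes $O$ onto $O'$.
\end{lem}

\demo The components of $[-2,2]\setminus O$ correspond to the cuts $\mathcal T=\mathcal T_-\sqcup\mathcal T_+$, where
$\mathcal T_-<\mathcal T_+$. If one of the parts is empty, or $\mathcal T_-$ has a maximum, or $\mathcal T_+$ has a
minimum, then the component has positive length, by the remark on neighbourhoods.

In the remaining case, take $u\in\mathcal T_-$ and $v\in\mathcal T_+$. Their longest common prefix $w$ belongs to
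$\mathcal T$ and satisfies $u\leqslant w\leqslant v$, and the component lies in $I_w$. By moving $u$ and $v$ towards the
cut, we can make $w$ avoid any given finite set. So $I_w$ is arbitrarily short, and the component is a point.

Thus the order alone determines which components are points. Following the given isomorphism, map each $O_w$ and each
component affinely onto its counterpart. This is an increasing bijection of $[-2,2]$. \qed

\begin{prop}\label{build}
Let $d\geqslant 4$, and let $(e,j)\mapsto(w_{e,j},s_{e,j})$, for $e\geqslant 0$ and $j\geqslant 1$, be a computable
family of pairs of binary words. If $d=4$, assume that all the $s_{e,j}$ are empty. Then there are $\mu$ and
homeomorphisms $f_{e,t}$ of $X$, for $t\in[-1,1]$, with the following properties.
\begin{itemize}
\item[(i)] The map $(t,b)\mapsto f_{e,t}(b)$ is rational PL and can be computed from $e$. All the $f_{e,t}$ satisfy
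(A1) and agree on $B\times\{|\alpha|\geqslant 2\}$.
\item[(ii)] Suppose that the words $w_{e,j}$ for which $t\in\Int I_{s_{e,j}}$ are distinct and form a tree $\mathcal T$.
Then $f_{e,t}$ is admissible, and $O(f_{e,t})=\bigcup_{w\in\mathcal T}O_w$ for some non-empty open intervals $O_w\subset
I_{w\$}$.
\end{itemize}
\end{prop}

\demo Write $q=(x,\xi,z)\in\R\times\R^{d-4}\times\R$. We call $z$ the \emph{height} of $p=(y,q)$. When $z>0$, the
\emph{direction} of $p$ is the point $(x,y,\xi)/z$ of $\R^m$, where $m=d-2$. If $d=4$, then $\xi$ and the labels are to
be omitted from what follows, and $f_{e,t}$ does not depend on $t$.

\medskip\noindent
\textbf{Step 1: the machine.} Let $w_{e,0}$ and $s_{e,0}$ be empty. We use two further letters $\#$ and $\Box$, and a
state $*$ which is left by a single rule. This rule only changes the state; call its left side $\rho_*$. For any word
$v$ not containing $\$$, put
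 $$
c(e,j,v)=(*,\ w_{e,j}\$,\ 1^j0^e\#v\$).
 $$
Extend $\theta_0$ and $\theta_1$ from $[-1,1]$ to rational PL homeomorphisms $\bar\theta_0,\bar\theta_1$ of $[-2,2]$,
and define $\bar\theta_s$ for binary words $s$ by composition. We take one machine with the following behaviour.
\begin{itemize}
\item Started at $c(e,j,v)$, it next reaches the state $*$ at $c(e,j+1,\Box^{\,n}v)$, where $n$ depends only on $e$ and
$j$. The labels used on the way have composite $\bar\theta_{s_{e,j+1}}\bar\theta_{s_{e,j}}^{\,-1}$.
\item Started at any other configuration with state $*$, it never returns to $*$.
\end{itemize}
Such a machine reads $e$ and $j$, checks the first word, and halts if the check fails. It then computes the new data,
makes one labelled step for each letter of $s_{e,j}$ and of $s_{e,j+1}$, and moves its spare cells past the symbol $\#$
as blanks. It never reads $v$.

Fix $e$, and let $c_0=c(e,0,\emptyset),c_1,c_2,\ldots$ be the successive configurations with state $*$ on the run from
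$c_0$. They are the only configurations with state $*$ in their component. Indeed, the run from any such configuration
reaches some $c_j$. On any run, the last visit to $*$ before $c_j$ can only be $c_{j-1}$, and there can be no visit
before $c_0$.

Apply Proposition~\ref{sim}, taking $K_{\rho_*}=[-1,1]\times[5,7]\times[-2,2]^{d-4}$ and all the other $K_\rho$ in
$\{x<-3\}$. Extend the resulting map $g$ by the identity to $\R^m$. It does not depend on $e$. Put
$\delta_j=(c_j,\rho_*)$. By Lemma~\ref{walk}, we have $\delta_j=\tau^{k_j}\delta_0$ with $0=k_0<k_1<\cdots$, and
$g^{k_j}\chi_{\delta_0}=\chi_{\delta_j}\bar\theta_{s_{e,j}}$.

Define $b_e\colon\R^m\to[0,1]$ by $b_e(\chi_{\delta_0}(r))=(1-\sum_i|r_i|)^+$ for $r\in K$, and $b_e=0$ outside
$[\delta_0]$. The function $b_e\circ g^{-k}$ is supported in $[\tau^k\delta_0]$. The orbit of $\delta_0$ is infinite, so
these supports are disjoint. For $k\geqslant 1$, the support lies in $K_{\rho_*}$ if $k$ is one of the $k_j$, and in
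$\{x<-3\}$ otherwise.

\medskip\noindent
\textbf{Step 2: the machine acts on directions.} Let $\widehat g\colon\R^{d-1}\to\R^{d-1}$ preserve heights, act by
$g^{-1}$ on directions, and be the identity on $\{z\leqslant 0\}$. Let $\widehat b_e(p)$ be $z$ times the value of $b_e$
at the direction of $p$, and $0$ if $z\leqslant 0$. Both maps are continuous, and linear on each of finitely many
rational cones. Fix a rational $\mu\leqslant 1/100$ so small that $\mu\widehat g$ is $\frac12$-Lipschitz.

Consider the slice of points with height $2\mu$ and direction in $[-9,9]^m$. Take the two cones over it with apices $0$
and the point of height $4\mu$ on the $z$-axis. Cone off the restriction of $\widehat g$ to the slice towards both
apices, and extend by the identity. This gives a rational PL homeomorphism $G$, supported in $\Int(\mu B)$ and equal to
$\widehat g$ on $\{z\leqslant 2\mu\}$. Define
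 $$
\gamma\colon B\to\mu B,\quad \gamma(p)=G(\mu p),\qquad\qquad \psi(p)=\varepsilon\min\big(\widehat b_e(p),\
(2\mu-z)^+\big),
 $$
where the rational number $0<\varepsilon\leqslant 1$ will be chosen below.

The map $\gamma$ equals $\varphi$ on $\partial B$. It equals $\mu\widehat g$ on $B\cap\{z\leqslant 2\}$, which contains
$\mu B$. The function $\psi$ is supported in $\Int(\mu B)$, and equals $\varepsilon\widehat b_e$ on $\{z\leqslant\mu\}$.
By Step~1, at most one term of the sum
 $$
\Phi(p)=\sum_{k\geqslant 1}\psi(\gamma^k(p)),\qquad p\in B,
 $$
is non-zero at any point. So $\Phi$ is the supremum of its terms. It follows that $0\leqslant\Phi\leqslant 1/2$, and
that $\Phi$ has Lipschitz constant at most $\mathrm{Lip}(\psi)\,\mathrm{Lip}(\gamma)$.

\medskip\noindent
\textbf{Step 3: the segment $S$ is led through the machine.} For $r\geqslant 0$, let $\clip(v,r)$ be obtained by
replacing each coordinate of $v$ by the nearest point of $[-r,r]$. We define a rational PL map
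$\lambda(y,\alpha,t)=(x,\xi,z)$ with $|\lambda|\leqslant 3$ and $\xi=(\xi_1,0,\ldots,0)$. It is zero for $y\leqslant 2$.
On $2\leqslant y\leqslant 3$ the coordinate $x$ rises linearly to $2$, and then on $3\leqslant y\leqslant 4$ the
coordinate $z$ rises linearly to $1$. For $4\leqslant y\leqslant 6$ we put
 $$
x=2+\clip\big(\alpha-2,\ 5(y-4)\big),\qquad \xi_1=\clip\big(t,\ \min(y-4,\,(2-|\alpha|)^+)\big),\qquad z=1.
 $$
Finally, $\lambda(y,\alpha,t)=\lambda(12-y,\alpha,t)$ for $y\geqslant 6$. Define
\begin{align*}
\Lambda(y,q,\alpha)&=\Big(y,\ q+\clip\big(\lambda(y,\alpha,t),\,(3-|q|/2)^+\big),\ \alpha\Big),\\
\Psi(p,\alpha)&=\Big(p,\ \alpha+\min\big(\psi(p),\,(1-|\alpha|/2)^+\big)\Big).
\end{align*}
Each of these adds to one variable a $\frac12$-Lipschitz function of that variable, so both are homeomorphisms. The
first is supported in $\{2\leqslant y\leqslant 10,\ |q|\leqslant 6\}\times J$, which is disjoint from $\mu B\times J$.
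Put
 $$
f_{e,t}=\Psi\circ(\gamma\times\id)\circ\Lambda \quad\text{on } B\times J,
 $$
and define $f_{e,t}$ by (A1) elsewhere. The two definitions agree on $\partial B\times J$. Where $|\alpha|\geqslant 2$,
the map $\Psi$ is the identity and $\Lambda$ does not depend on $t$.

\medskip\noindent
\textbf{Step 4: the limits.} Let $(p,\alpha)\in B\times J$, and write $\Lambda(p,\alpha)=(p',\alpha)$. After one step,
the orbit stays in $\mu B\times J$, where $\Lambda$ is the identity. So the first component of $f_{e,t}^k(p,\alpha)$ is
$\gamma^k(p')$, which tends to $0$ uniformly. The second component changes at most once, and a change at time $k$ has
size at most $|\gamma^k(p')|$. This proves (A2), with
\begin{equation}\label{omega}
\Omega_p(\alpha)=\alpha+\min\big(\Phi(p'),\ (1-|\alpha|/2)^+\big).
\end{equation}
The point $p'$ is a Lipschitz function of $\alpha$, uniformly in $p$ and $t$. So we can compute from $e$ a value of
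$\varepsilon$ for which $\alpha\mapsto\Phi(p')$ is always $\frac12$-Lipschitz. With this choice, (A3) and (i) hold.

Now let $p=(y,0)\in S$. Then $p'=(y,\lambda(y,\alpha,t))$ has height $z\in[0,1]$, and $\gamma^k(p')=(\mu\widehat
g)^k(p')$ has height $\mu^kz$. If $z=0$, then $\Phi(p')=0$. Otherwise, $\Phi(p')$ is the value of
$z\sum_{k\geqslant 1}\varepsilon\mu^k\,b_e\circ g^{-k}$ at the direction of $p'$. If $0<z<1$, then this direction has
first coordinate $2/z>1$. If $z=1$, then it has first coordinate at least $-3$. By Step~1, we get $\Phi(p')=0$ unless
$5\leqslant y\leqslant 7$ and $|\alpha|\leqslant 1$. In that case the direction is $(\alpha,y,t,0,\ldots,0)$, and the
minimum in~(\ref{omega}) is $\Phi(p')$. Therefore, on all of $S\times J$,
\begin{equation}\label{tents}
\Omega_{(y,0)}(\alpha)=\alpha+\sum_{j\geqslant 1}\varepsilon\mu^{k_j}
\Big(r_j-\frac{|\alpha-\alpha_j|}{u_j}-\frac{|y-y_j|}{v_j}\Big)^+ .
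\end{equation}
Here $[\alpha_j-u_j,\alpha_j+u_j]=I_{w_{e,j}\$}$ and $[y_j-v_j,y_j+v_j]\subset 6+I_{1^j}$ are the first two factors of
the box $[\delta_j]$. Also, $r_j=1-|\theta_{s_{e,j}}^{-1}(t)|$ if $d\geqslant 5$, and $r_j=1$ if $d=4$.

Assume the hypothesis of (ii). Then $r_j>0$ exactly when $t\in\Int I_{s_{e,j}}$, and only these $j$ contribute
to~(\ref{tents}). Their words $w=w_{e,j}$ are distinct, so the intervals
 $$
O_w=\{\alpha\mid|\alpha-\alpha_j|<u_jr_j\}\subset I_{w\$}
 $$
have the disjoint neighbourhoods $\theta_w(V)$. The intervals $6+I_{1^j}$ shrink to a point $y_\infty$, so $y_j\to
y_\infty$ and $v_j\to 0$.

Let $y_0(\alpha)$ be $y_j$ on $I_{w\$}$, and interpolate linearly to $y_\infty$ inside $\theta_w(V)$. Let it be
$y_\infty$ on the rest of $[-1,1]$, and interpolate to the value $6$ on $\{|\alpha|\geqslant 2\}$. Put
$y_\pm=y_0\pm\sum_jv_j(r_j-|\alpha-\alpha_j|/u_j)^+$. These functions are continuous, and~(\ref{tents}) shows that they
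satisfy (A4), with $O(f_{e,t})=\bigcup_{w\in\mathcal T}O_w$. \qed

Every linear order $L$ on $\N$ is isomorphic to a tree, namely its binary search tree. Place $1$ at the empty word. To
place $i>1$, start at the empty word, and pass from an occupied word $w$ to $w0$ or $w1$ according as $i$ is smaller or
larger in $L$ than the occupant of $w$. Stop at the first unoccupied word, and call it $w_i(L)$. Then $i\mapsto w_i(L)$
is an isomorphism of $L$ onto a tree $\mathcal T(L)$, and $w_i(L)$ depends only on the restriction of $L$ to
$\{1,\ldots,i\}$.

\begin{cor}\label{orders}
In Proposition~\ref{build}, suppose that (ii) applies to $(e,t)$ with the tree $\mathcal T(L^\sharp)$, and to $(e',t')$
with the tree $\mathcal T(L'^\sharp)$. Then $f_{e,t}\sim f_{e',t'}$ if and only if $L\cong L'$.
\end{cor}

\demo If $L\cong L'$, use Lemma~\ref{gaps} and Theorem~\ref{main}~(i). Conversely, by Theorem~\ref{main}~(ii), a
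conjugacy gives a bijection between the components of $O(f_{e,t})$ and those of $O(f_{e',t'})$ which preserves or
reverses their order. Now apply Lemma~\ref{sharp}. \qed

\section{Negative results}\label{negative}

\subsection{Dimension at least two}

The first result needs only Section~\ref{machines}. A perturbation supported in a box can be moved along the orbit of
the box by conjugation, so conjugacy can test whether two boxes lie in the same orbit.

\begin{thm}\label{two}
Let $d\geqslant 2$. There are $g\in G_d$ and a computable sequence $f_n\in G_d$ such that, for every group $\Gamma$ with
$G_d\leqslant\Gamma\leqslant\Homeo(M)$, the set $\{n\mid f_n \text{ is conjugate to } g \text{ in }\Gamma\}$ is not
recursive. In particular, the conjugacy problem and the topological conjugacy problem for $G_d$ are unsolvable.
\end{thm}

\demo Take $A_0$ and $A_1$ from (F1), and a machine with trivial labels and two initial states $\sigma_+$ and
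$\sigma_-$. From $(\sigma_\pm,1^n\$,\$)$ it searches for $n$ in $A_0$ and $A_1$. It keeps the sign in its state, but
otherwise ignores it. If $n\in A_0$, it forgets the sign and halts. If $n\in A_1$, it halts and keeps the sign. Let
$\delta_n^\pm$ be the outgoing darts at the two initial configurations. By Lemma~\ref{walk}, they lie in the same finite
cycle of $\tau$ if $n\in A_0$, and in different finite cycles if $n\in A_1$.

Let $g$ be given by Proposition~\ref{sim}, with $m=d$ and $C=[-9,9]^d$. Fix a rational PL homeomorphism $k$ of $K$ which
is the identity on $\partial K$ and is $r\mapsto r/2$ near $0$. Let $k_\delta$ be $\chi_\delta k\chi_\delta^{-1}$ on
$[\delta]$, and the identity elsewhere. The maps $k_\delta$ commute with each other, and $gk_\delta
g^{-1}=k_{\tau\delta}$. Put
 $$
f_n=g\,k_{\delta_n^+}\,k_{\delta_n^-}^{-1}.
 $$

Let $n\in A_0$, and write $\delta=\delta_n^+$ and $\delta_n^-=\tau^j\delta$. For
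$h=k_{\tau\delta}k_{\tau^2\delta}\cdots k_{\tau^j\delta}\in G_d$ we have
 $$
hgh^{-1}=g\,(g^{-1}hg)\,h^{-1}=g\,k_\delta\,k_{\tau^j\delta}^{-1}=f_n.
 $$

Let $n\in A_1$. Let $N$ be a common multiple of the lengths of the two cycles, and let $U$ be the union of their boxes.
Both $g$ and $f_n$ preserve the compact set $U$, and they agree outside it. Since $g^N$ is the identity on $U$, every
isolated fixed point of $g^N$ lies outside $U$, and is an isolated fixed point of $f_n^N$. On $[\delta_n^+]$, the map
$f_n^N$ is conjugate to a positive power of $k$, so it has one more isolated fixed point there. A PL map has finitely
many isolated fixed points. Hence $f_n\not\sim g$.

So the set in the statement contains $A_0$ and is disjoint from $A_1$. \qed

\subsection{Dimension at least four}

\begin{thm}\label{four}
Let $d\geqslant 4$. For every uniformly computable sequence $(L_e)$ of linear orders on $\N$, there is a computable
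sequence $f_e\in G_d$ such that
 $$
f_e\sim f_{e'}\quad\Longleftrightarrow\quad L_e\cong L_{e'}.
 $$
Consequently, there is $f_0\in G_d$ such that $\{f\in G_d\mid f\sim f_0\}$ is $\Sigma^1_1$-complete.
\end{thm}

\demo Apply Proposition~\ref{build} with $w_{e,j}=w_j(L_e^\sharp)$ and with all the $s_{e,j}$ empty. Let $f_e$ be
$f_{e,0}$, extended to $C$ by a map from Lemma~\ref{collar} which is the same for all $e$. The equivalence is
Corollary~\ref{orders}. The last assertion follows from (F2). \qed

\begin{cor}
For $d\geqslant 4$, there are two elements of $G_d$ which are topologically conjugate, but not by any computable
homeomorphism.
\end{cor}

\demo The set of $f\in G_d$ which are conjugate to $f_0$ by a computable homeomorphism is arithmetical. So it is a
proper subset of the $\Sigma^1_1$-complete set above. \qed

\subsection{A family with one parameter}

\begin{thm}\label{five}
Let $d\geqslant 5$. There is a rational PL map $[-1,1]\times C\to C$, $(t,b)\mapsto f_t(b)$, such that each $f_t$ is a
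homeomorphism equal to the identity on $\partial C$, and
 $$
\{(t,t')\in[-1,1]^2\mid f_t\sim f_{t'}\}
 $$
is a complete analytic set. Moreover, isomorphism on any Borel class of countable structures is Borel reducible to this
equivalence relation.
\end{thm}

\demo The \emph{code} of a linear order on $\N$, or on $\{1,\ldots,i\}$, is the binary sequence which records the
comparisons of the pairs $(1,2),(1,3),(2,3),(1,4),\ldots$ For an order $L$ on $\N$, let $t(L)$ be the common point of
the intervals $I_s$, where $s$ runs through the prefixes of the code of $L$. For a binary word $s$, we have
$t(L)\in\Int I_s$ exactly when $s$ is such a prefix.

List computably, without repetition, all the linear orders $R_1,R_2,\ldots$ on the sets $\{1,\ldots,i\}$, $i\geqslant
1$. If $R_j$ has $i$ elements, let $w_{e,j}=w_i(R_j)$, and let $s_{e,j}$ be the code of $R_j$; there is no dependence on
$e$. Apply Proposition~\ref{build}, and let $f_t$ be $f_{0,t}$, extended to $C$ by one fixed map from
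Lemma~\ref{collar}.

We have $t(L)\in\Int I_{s_{0,j}}$ exactly when $R_j$ is a restriction of $L$. So Proposition~\ref{build}~(ii) applies at
$t(L)$, with the tree $\mathcal T(L)$. By Corollary~\ref{orders}, the continuous map $L\mapsto t(L^\sharp)$ reduces
isomorphism of linear orders to the relation in the statement. That relation is analytic, since it is the projection of a
closed subset of the Polish space $[-1,1]^2\times\Homeo(M)$. Now use (F3). \qed

In particular, no Borel function of $t$ with values in a Polish space is a complete invariant of topological conjugacy
for this family.

\section{Open problems}\label{open}

\noindent {\bf Question 1.} What is the exact complexity of the topological conjugacy problem for $G_2$ and $G_3$?

\medskip \noindent{\it Commentary.} In these dimensions we have only proved that it is unsolvable. The construction in
Section~\ref{realize} uses two coordinates for the machine, one for the height, and one for the arc of fixed points. In
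dimension three, the directions normal to an arc form a circle, and Lemma~\ref{extend} fails on a circle.

\bigskip

\noindent {\bf Question 2.} Do Theorems~\ref{four} and~\ref{five} hold for volume preserving PL homeomorphisms?

\medskip \noindent{\it Commentary.} Our proof hides the computation at an attracting arc, which a volume preserving map
cannot have.

\bigskip

\noindent {\bf Question 3.} Is there a finite dimensional algebraic family of real algebraic diffeomorphisms on which
topological conjugacy is not Borel?

\medskip \noindent{\it Commentary.} The map $\widehat g$ is not differentiable at the origin. A differentiable map acts
projectively on the directions at a fixed point, so the computation would have to be hidden in some other way.

\end{document}
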